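\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wS}{\widetilde\Sigma}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[A Fourier transform between simply laced groups]{A Fourier transform between simply laced groups:\\ Stokes data, threefolds and scattering}
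\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct isomorphisms between moduli spaces of Stokes data for different simply laced groups, including the exceptional ones. The Fourier transform exchanges two projections of a plane curve; our isomorphisms exchange two fibrations of a threefold by ADE surfaces.

(1) A pencil of such fibrations on an affine threefold, subject to conditions at infinity, gives irregular classes for several groups. We prove that their wild character varieties are Poisson isomorphic. This relates each two of the groups $D_4$, $E_6$, $E_7$, $E_8$, and it applies to classes with several levels.

(2) Each Du Val hyperplane section of an isolated compound Du Val singularity gives a moduli stack of Stokes data for the corresponding group. We prove, with no further hypothesis, that this stack depends only on the threefold singularity.

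The isomorphisms are obtained by propagating Stokes factors along a finite planar graph.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{General context: The Fourier transform and other structure groups}

The Stokes data of irregular connections with a given irregular class form a Poisson variety, the \emph{wild character variety}. It is defined for any complex reductive structure group \cite{Bo,BY}. A basic problem is to understand when two such varieties are isomorphic. Coincidences of this kind lie behind the different Lax representations of the Painlev\'e equations, and behind dualities between Argyres--Douglas theories.

For general linear groups, the main source of isomorphisms is the Fourier transform, whose effect on Stokes data is described in \cite{Mo,DH1}. Dou\c cot and Hohl \cite{DH2} recently identified it with Gale duality in the case of symmetric irregular classes, where it exchanges rank $a$ and slope $b/a$ with rank $b-a$ and slope $b/(b-a)$. Both descriptions rest on linear algebra: One forms direct sums and quotients of spaces of solutions. These operations have no meaning for a principal $E_8$-bundle, and the Fourier transform of an associated vector bundle has no reason to carry an exceptional structure group.

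The aim of this article is to construct isomorphisms of Fourier type which change the Dynkin type of the group.

\subsection{Our setup: From plane curves to threefolds}

In the case studied in \cite{DH2}, the two irregular classes come from a single curve $\xi^a=z^{b-a}$, projected to the $z$-line or to the $\xi$-line. Replace this curve by the threefold
\[
x^2+y^2+\xi^a-z^{b-a}=0 .
\]
The fibres of $z$ are then deformations of the surface singularity $A_{a-1}$, and those of $\xi$ are deformations of $A_{b-a-1}$.

This makes sense in all simply laced types. Suppose that a threefold with a volume form $\Omega$ has a function $\ell$ whose fibres are deformations of a Du Val singularity. Let $G$ be the adjoint group of the same type, with Cartan subalgebra $\ft$ and Weyl group $W$. The roots $\alpha$ of $G$ are classes in $H_2(\ell^{-1}(u))$, and their periods
\begin{equation}\label{eq:period}
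\alpha(f(u))=\int_\alpha \Omega/d\ell
\end{equation}
define a map $f$ to $\ft/W$. The exponential factors are given by $\int f\,du$. This is the dictionary between threefolds and Hitchin systems of Diaconescu--Donagi--Pantev \cite{DDP} and, for irregular singularities, of Wang--Xie \cite{WX}. In physics one expects the resulting theory to depend only on the threefold \cite{CNV,WX}. We prove two statements of this kind for Stokes data.

\subsection{Isomorphisms of wild character varieties}

Consider an affine threefold $Y\subset\CC^4$ with one of the equations
\[
x^2+y^2+q=0,\qquad x^2+ay^2+by+q=0,\qquad x^2+y^3+py+q=0 .
\]
Here $a,p,q\in\CC[z,\xi]$, $\deg a=1$ and $b\in\CC$. In the third case we assume $\deg p\le 3$ and $\deg q\le5$. We call a linear form $\ell$ in $(z,\xi)$ an \emph{admissible direction} if its fibres are ADE surfaces of a fixed type, all the periods \eqref{eq:period} tend to infinity with $u$, and $f\,du$ has no residue at infinity (see Definition \ref{def:admissible}). It then defines a group $G_\ell$ and an irregular class $\Theta_\ell$ at infinity, all of whose levels are $>1$. Let $\cB(G_\ell,\Theta_\ell)$ be the moduli stack of Stokes data of $G_\ell$-connections on the affine line with this class.

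\begin{theorem}[Theorem \ref{thm:global}]\label{thm:A}
Suppose that all but finitely many directions are admissible. Then for any two admissible directions $\ell$ and $\ell'$ there is an isomorphism of algebraic stacks
\[
\cB(G_\ell,\Theta_\ell)\simeq\cB(G_{\ell'},\Theta_{\ell'}),
\]
which induces a Poisson isomorphism of wild character varieties.
\end{theorem}

In the first family, the classes $\Theta_z$ and $\Theta_\xi$ come from the two projections of the curve $q=0$, so they are related as in the stationary phase formula. The second family involves even orthogonal groups, and the third involves $D_4$, $E_6$, $E_7$ and $E_8$.

\subsection{Stokes data of compound Du Val singularities}

The local version needs no admissibility condition. A threefold singularity $X$ is \emph{compound Du Val} if some hyperplane section $\{t=0\}$ is a Du Val singularity. The isolated ones are exactly the Gorenstein terminal threefold singularities \cite{Re}. Different sections of the same $X$ may have different Dynkin types. Each of them defines, by \eqref{eq:period}, a Stokes diagram on a small circle, and hence a moduli stack $\cB(X,t)$. This is a braid stack of the kind attached to algebraic braids by Trinh \cite{Tr}, see also \cite{BBMY}.

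\begin{theorem}[Theorem \ref{thm:local}]\label{thm:B}
Let $X$ be an isolated compound Du Val singularity. The stack $\cB(X,t)$ is smooth, and its dimension is the Milnor number of $X$. Up to isomorphism, it does not depend on the Du Val section $t$.
\end{theorem}

When $X$ and $t$ are weighted homogeneous, $\cB(X,t)$ is the stack $\cB(G,s)$ of Stokes data for an isoclinic irregular class of slope $s=\operatorname{wt}(\Omega)/\operatorname{wt}(t)$. Such classes generalise the symmetric classes of \cite{DH2}.

\begin{corollary}[\S\ref{subsec:homogeneous}]\label{cor:table}
In each row of the following table, the two wild character varieties are Poisson isomorphic.
\[
\begin{array}{l|c|c|c}
\text{threefold}&(G,s)\text{ for }z&(G,s)\text{ for }\xi&\text{dimension}\\ \hline
x^2+y^2+\xi^a+z^{b-a}&(A_{a-1},\,b/a)&(A_{b-a-1},\,b/(b-a))&(a-1)(b-a-1)\\
x^2+y^3+\xi^3+z^4&(D_4,\,5/3)&(E_6,\,5/4)&12\\
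x^2+y^3+\xi^3+yz^3&(D_4,\,7/4)&(E_7,\,7/6)&14\\
x^2+y^3+\xi^3+z^5&(D_4,\,11/6)&(E_8,\,11/10)&16\\
x^2+y^3+\xi^4+yz^3&(E_6,\,11/8)&(E_7,\,11/9)&21\\
x^2+y^3+\xi^4+z^5&(E_6,\,17/12)&(E_8,\,17/15)&24\\
x^2+y^3+y\xi^3+z^5&(E_7,\,23/18)&(E_8,\,23/20)&28
\end{array}
\]
\end{corollary}

The first row, where $a\geq2$ and $b-a\ge2$, contains the varieties compared in \cite{DH2}. More generally, in type $A$ the Stokes data attached to a plane curve singularity depend only on its Legendrian link \cite{STWZ}. The rows given by sums of pure powers are predicted by \cite{CNV}, and a single row could presumably be checked by mutating the quivers of Shen--Weng \cite{SW}. For a fixed group, Jakob--Kamgarpour--Le--Trinh \cite{JKLT} show that the cohomology of the braid variety of an algebraic braid depends only on root valuations. We do not know of an earlier general comparison between different Dynkin types.

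Theorem \ref{thm:B} gives infinitely many exceptional isomorphisms. For instance, the threefold $x^2+y^3+(z-\xi)^2(\xi^2+z^3)+z^m=0$ has sections of types $E_6$ and $E_8$, and its Milnor number tends to infinity with $m$.

\subsection{The isomorphisms from scattering}

We join the two fibrations by a pencil. Near a special member we have two groups, one of which is a simple factor of a Levi subgroup of the other. Their Stokes diagrams appear on an inner and on the outer boundary of a disc with holes. An Euler characteristic count shows that $f\,du$ has an equivariant primitive $Q$ on this surface. We transport Stokes factors from the holes to the outer boundary along the finite graph where some $\alpha(Q)$ is real. A maximum principle shows that the resulting map is injective, and a count of units shows that it is surjective. This is Theorem \ref{thm:scattering}, which holds for any adjoint semisimple group.

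The transport rule is that of the new Stokes lines of Berk--Nevins--Roberts \cite{BNR} and of the spectral networks of Gaiotto--Moore--Neitzke \cite{GMN}. These were extended to reductive groups by Ionita--Morrissey \cite{IM} and studied for exact Lagrangians by Casals--Nho \cite{CN}. In those works the input is abelian, whereas here it is a whole space of Stokes data. Our use of the maximum principle is inspired by the harmonic maps to buildings of \cite{KNPS}.

\subsection{Outlook}

We work only on the Betti side of the Riemann--Hilbert correspondence, and our isomorphisms depend on choices, notably on a path in the pencil. We do not prove that in type $A$ they agree with the map induced by the Fourier transform of D-modules, nor that they are compositions of cluster mutations. It would be interesting to settle these points, and to allow singularities at finite distance.

\subsection*{Structure of the article}

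Section \ref{sec:stokes} describes the spaces of Stokes representations that we need. Section \ref{sec:scattering} contains the scattering theorem. We deduce Theorem \ref{thm:B} and Corollary \ref{cor:table} in Section \ref{sec:local}, and Theorem \ref{thm:A} in Section \ref{sec:global}. Section \ref{sec:example} treats an example with two levels.

\section{Stokes representations}\label{sec:stokes}

In this section, we define Stokes representations in a way that applies both to large and to small circles, and we describe their moduli spaces.

Let $G$ be a connected complex reductive group. Let $T$ be a maximal torus with Lie algebra $\ft$, and write $\Phi$ for the root system, $r$ for its rank and $W$ for the Weyl group. Put $T_\ad=T/Z(G)$ and $\delta=\prod_{\alpha\in\Phi}\alpha$. We fix a nondegenerate invariant symmetric form on the Lie algebra. In simply laced types, we normalise it so that the coroots have square length $2$.

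For $v\in\ft$, let $U(v)$ be the unipotent group generated by the root groups $U_\alpha$ with $\alpha(v)\in\RR_{>0}$. As a variety, it is the product of these root groups in any order. If no $\alpha(v)$ is real, let $B(v)\supset T$ be the Borel subgroup whose roots are those with $\Im\alpha(v)<0$.

\subsection{Positive loops}

\begin{definition}
A \emph{positive loop} with monodromy $w\in W$ is a continuous map $Q\colon\RR\to\ft$ with $Q(\theta+2\pi)=wQ(\theta)$, such that each $\alpha(Q)$ is nowhere zero and has strictly increasing argument. Its \emph{singular directions} are the $\theta$ with $U(Q(\theta))\ne1$.

We call $Q$ \emph{steep} if it is homotopic, through positive loops, to $e^{i\theta}f(\theta)$ for some positive loop $f$. Its \emph{degree} $N$ is then the winding number of $\delta(f)$.
\end{definition}

\begin{definition}
A \emph{Stokes representation} for $Q$ consists of a lift $n\in N_G(T)$ of $w$ and a locally constant $G$-valued function $g$ on the complement of the singular directions, such that
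\[
S_\theta:=g(\theta^-)^{-1}g(\theta^+)\in U(Q(\theta)),\qquad g(\theta+2\pi)\,n=g(\theta).
\]
The function $g$ is taken up to left translation.
\end{definition}

If $\theta_1<\dots<\theta_m$ are the singular directions in one period, the Stokes representations form the affine variety
\[
\cR(Q)=\{(S_1,\dots,S_m,n)\mid S_i\in U(Q(\theta_i)),\ n\text{ lifts }w,\ S_1\cdots S_m\,n=1\}.
\]
The torus acts by conjugation, and we put $\cB(Q)=[\cR(Q)/T_\ad]$. Since $n$ is determined by the $S_i$, these spaces depend only on the adjoint group, and they are products over its simple factors.

\subsection{The two-form}

For $G$-valued maps put $(a|b)=\frac12(a^{-1}da\wedge db\,b^{-1})$ and $(a_1|\cdots|a_m)=\sum_i(a_1\cdots a_{i-1}|a_i)$, as in \cite{Me}. One has the standard identity
\begin{equation}\label{eq:cocycle}
(\cdots|a|b|\cdots)=(\cdots|ab|\cdots)+(a|b).
\end{equation}
The form $(a|b)$ vanishes if $a$ or $b$ is constant, or if $ab=1$. It also vanishes if one argument lies in a group $U(v)$ and the other lies in the same group or in $N_G(T)$. We equip $\cR(Q)$ with the $T$-invariant form
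\[
\varpi=(S_1|\cdots|S_m|n).
\]

Let $[n]$ be the $T$-conjugacy class of the image of $n$ in the adjoint group. The \emph{leaves} of $\cB(Q)$ are the connected components of the fibres of $[n]$ on the locus with trivial stabilisers. Up to sign, the contraction of $\varpi$ with $h\in\ft$ is $\frac12(h,n^{-1}dn+dn\,n^{-1})$. Hence the restriction of $\varpi$ to a fibre of $n$ descends to the leaves. We call an isomorphism between two such stacks \emph{compatible} if it matches the leaves and their two-forms.

\begin{lemma}\label{lem:homotopy}
A homotopy of positive loops induces a $T$-equivariant isomorphism between the varieties $\cR(Q)$, which preserves $n$ and $\varpi$.
\end{lemma}

\begin{proof}
By compactness it suffices to treat a loop $Q'$ close to $Q$. A singular direction $\theta$ of $Q$ splits into nearby singular directions of $Q'$, and each root of $U(Q(\theta))$ occurs at exactly one of them. Multiplication therefore identifies the product of their groups with $U(Q(\theta))$. The form is preserved by \eqref{eq:cocycle}.
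\end{proof}

\begin{remark}\label{rem:wild}
Let $\Theta(u)$ be a Puiseux polynomial representing an irregular class at infinity, and suppose that each $\alpha(\Theta)$ has degree $>1$. Its restriction $Q$ to a large circle is steep, by the linear homotopy to $u\,d\Theta/du$. Grouping nearby singular directions as above identifies $\cR(Q)$ with the wild representation variety of \cite{BY}. (Those authors use the directions of maximal decay, which amounts to replacing $Q$ by the homotopic loop $-Q$.) We write $\cB(G,\Theta)=\cB(Q)$.

Up to an overall sign, $\varpi$ is the twisted quasi-Hamiltonian form of \cite[Theorem 1]{BY}. The leaves are thus the symplectic leaves, and a compatible isomorphism induces a Poisson isomorphism between the affine quotients $\cR(Q)/\!\!/T$.
\end{remark}

\subsection{The geometry of steep loops}

The variety $\cR(Q)$ of a steep loop is a double Bott--Samelson cell in the sense of \cite{SW}. We give direct proofs of the two properties that we use.

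\begin{proposition}\label{prop:steep}
Let $Q$ be steep of degree $N$.
\begin{enumerate}
\item $\cR(Q)$ is equivariantly isomorphic to the complement of exactly $r$ irreducible hypersurfaces in a faithful $N$-dimensional representation of $T_\ad$. In particular $N\ge r$. If $N=r$, then $T_\ad$ acts simply transitively and $w$ is a Coxeter element.
\item Let $g,g'$ come from two Stokes representations, and suppose that $g^{-1}g'\in B(Q(\theta))$ for all nonsingular $\theta$. Then $g^{-1}g'$ is a constant element of $T$.
\end{enumerate}
\end{proposition}

\begin{proof}
Attach to $g$ the flags $gB(Q)g^{-1}$. The roots which leave $B(Q)$ at a singular direction $\theta$ are exactly those of $U(Q(\theta))$. So $S_\theta$ parametrises bijectively the flags in a prescribed relative position to the preceding flag. When a singular direction splits as in Lemma \ref{lem:homotopy}, the lengths of the relative positions add up, and the new flags are determined by the old ones. The hypothesis in (2) says that $g$ and $g'$ have the same flags. Both assertions are therefore invariant under homotopy.

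Reparametrising the two factors of $e^{i\theta}f(\theta)$ separately, we may assume that in each period $Q$ first follows $f$ and then makes a full scalar rotation. We start at a nonsingular direction of $f$, with Borel subgroup $B=TU$ and opposite Borel subgroup $B^-=TU^-$. During a half turn, the product of the Stokes factors ranges bijectively over the unipotent radical of the Borel subgroup at which the half turn starts.

(1) Let $S_1,\dots,S_m$ now be the factors met along $f$. Eliminating those of the two half turns, the relation defining $\cR(Q)$ becomes
\[
S_1\cdots S_m\,\dot w\in U^-TU,
\]
where $\dot w$ is any lift of $w$. Choose reduced words for the relative positions. The tuples $(S_i)$ then form the space $\CC^N$ of galleries starting at $B$ whose type is a certain word $s_{i_1}\cdots s_{i_N}$ with product $w$. The condition is that the last flag lies in the open $B^-$-orbit, whose complement is a divisor.

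Every simple reflection occurs in this word. Otherwise all the $B(f(\theta))$ would lie in one proper parabolic subgroup, and a root of its radical would satisfy $\Im\alpha(f)\le0$ for all $\theta$. The weights of $T$ on $\CC^N$ are the roots $s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$. They generate the root lattice, so $T_\ad$ acts faithfully.

Following Deodhar \cite{De}, stratify $\CC^N$ by the $B^-$-orbits $v_0=1,v_1,\dots,v_N\in W$ of the successive flags. Consider a letter $s$. If $vs>v$, the next flag either stays in the orbit $v$, with a parameter in $\CC^*$, or goes up to $vs$, with no parameter. If $vs<v$, it goes down to $vs$, with a parameter in $\CC$. So the codimension of a stratum is its number of upward steps. A stratum of codimension one with $v_N\neq1$ has one upward step and no downward step, and its upward step must be at the last occurrence of some letter. There are exactly $r$ such strata.

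If $N=r$, every letter occurs once and the weights form a basis of the root lattice. The $r$ hypersurfaces are $T$-stable, so they are the coordinate hyperplanes.

(2) Put $b=g^{-1}g'$. At the end of a half turn, $b$ still lies in the Borel subgroup at which the half turn started. By hypothesis it also lies in the opposite one. Hence $b=t\in T$. After the next singular direction $\theta$, we have $b\in tU(Q(\theta))\cap B(Q(\theta^+))=\{t\}$, and so on. Since there are half turns in every period, $b$ is constant.
\end{proof}

\section{Scattering of Stokes factors}\label{sec:scattering}

In this section, we construct Stokes representations for $G$ out of Stokes representations for Levi subgroups. We assume that $G$ is adjoint and semisimple.

\subsection{The scattering theorem}

Let $D\subset\CC$ be a closed disc. Let $D_0,\dots,D_k$ be disjoint closed discs in its interior, with centres $u_j$, and let $\Sigma$ be the complement in $D$ of their interiors. Let $\wS$ be the universal cover of $\Sigma$, with deck group $\pi$. A distinguished system of paths gives free generators $\gamma_0,\dots,\gamma_k$ of $\pi$. Each $\gamma_j$ translates a boundary line $\partial_j$ lying over $\partial D_j$, and $\gamma_0\cdots\gamma_k$ translates a line $\partial_\infty$ lying over $\partial D$. We parametrise these lines by the anticlockwise angle $\theta$.

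Fix Levi subgroups $L_j\supset T$, with root systems $\Phi_j$ of rank $r_j$ and Weyl groups $W_j$. Let $\fz_j\subset\ft$ be the common kernel of $\Phi_j$. Fix a homomorphism $w\colon\pi\to W$ with $w(\gamma_j)\in W_j$.

Let $Q\colon\wS\to\ft$ be holomorphic, including on a neighbourhood of the boundary, and equivariant: $Q\circ\gamma=w(\gamma)Q$. Suppose that no root vanishes at any value of $f=dQ/du$. We impose four conditions on the boundary.

\begin{enumerate}
\item[(S1)] $Q_j=Q|_{\partial_j}$ is a steep loop for $L_j$, and $Q_\infty=Q|_{\partial_\infty}$ is a steep loop for $G$. Their degrees satisfy $N=\sum_jN_j$.
\item[(S2)] For all $\alpha\in\Phi$, the function $\alpha(Q)$ has no zero on the boundary, and $\partial_\theta\arg\alpha(Q)>0$ at the boundary points where it is real.
\item[(S3)] At some point of each $\partial_j$, the group $B(Q)$ is defined and lies in a parabolic subgroup with Levi factor $L_j$.
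\item[(S4)] There is a regular dominant character $\lambda$ of $T$ with the following property. For each nonzero $\nu\in W\lambda-W\lambda$ and each $j$, the function $(u-u_j)\,\nu(f)$ has no zero on $\partial_j$, and its argument has positive derivative there.
\end{enumerate}

\begin{theorem}\label{thm:scattering}
Under these conditions there is a $T$-equivariant open immersion
\[
\sigma\colon\prod_{j=0}^k\cR(Q_j)\longrightarrow\cR(Q_\infty)
\]
such that $\sigma^*n=n_0\cdots n_k$ and $\sigma^*\varpi=\sum_j\varpi_j-(n_0|\cdots|n_k)$. If $\sum_jr_j=r$, then $\sigma$ is an isomorphism.
\end{theorem}

\begin{proof}
\emph{Step 1: Construction of $\sigma$.}
Let $\Gamma\subset\wS$ be the set where some $\alpha(Q)$ is real. Its image in $\Sigma$ is compact and semianalytic of dimension one, hence a finite graph. We subdivide it so that its boundary points and the zeros of the $\alpha(Q)$ are vertices, and so that the set $\Phi_e$ of roots with $\alpha(Q)>0$ is constant along each open edge $e$. We also coorient the edges.

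Each $\alpha(Q)$ is a local coordinate, so it is strictly monotone along $e$ when $\alpha\in\Phi_e$. We call the end of $e$ where it is smaller the \emph{source} of the pair $(e,\alpha)$, and we call its value there the \emph{mass} of the pair. By equivariance there are only finitely many masses.

Let Stokes representations for the $Q_j$ be given. The elements $n(\gamma_j)=n_j$ define a homomorphism $n\colon\pi\to N_G(T)$ lifting $w$. We attach to each vertex of $\partial_j$ the given Stokes factor, or $1$ if the vertex is not a singular direction for $L_j$. To the translates of these vertices by $\gamma\in\pi$ we attach the conjugates by $n(\gamma)$.

We look for elements $S_e=\prod_{\alpha\in\Phi_e}x_\alpha(c_{e,\alpha})$, where $x_\alpha$ parametrises $U_\alpha$, with the following properties at each vertex $p$.
\begin{itemize}
\item All the adjacent $S_e$ lie in $U(Q(p))$.
\item If $p$ is interior, the ordered product of the $S_e^{\pm1}$ around $p$ is $1$.
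\item If $p$ lies over some $\partial D_j$, their ordered product is the attached factor.
\end{itemize}
The first property says that $c_{e,\alpha}=0$ for the pairs of mass zero. The other two give one equation for each root $\alpha$ with $\alpha(Q(p))>0$, by taking the $\alpha$-coordinate in $U(Q(p))$. At an interior vertex, exactly two adjacent edges carry $\alpha$: an edge $e$ with source $p$, and an edge $e'$ of smaller mass. By homogeneity under $T$, the equation has the form
\begin{equation}\label{eq:recursion}
c_{e,\alpha}=\pm c_{e',\alpha}+\big(\text{a polynomial in the adjacent $c_{e'',\beta}$ with }\beta(Q(p))<\alpha(Q(p))\big).
\end{equation}
At a boundary vertex, (S2) and the Cauchy--Riemann equations show that the curve $\alpha(Q)>0$ is transverse to the circle, and that $\alpha(Q)$ increases along it away from the centre. So no pair has its source over $\partial D$. Over $\partial D_j$ we obtain \eqref{eq:recursion} again, with $c_{e',\alpha}$ replaced by a coordinate of the attached factor.

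There is thus exactly one equation for each pair, and it expresses $c_{e,\alpha}$ in terms of pairs of smaller mass. The system has a unique solution, which is a regular function of the data. By uniqueness, the solution is equivariant under $\pi$ and under $T$.

As $\wS$ is simply connected, there is a locally constant function $g\colon\wS\smallsetminus\Gamma\to G$ with jumps $g_-^{-1}g_+=S_e$. The function $p\mapsto g(\gamma p)n(\gamma)$ has the same jumps as $g$. For $\gamma=\gamma_j$ it agrees with $g$ on $\partial_j$, hence everywhere. Therefore
\begin{equation}\label{eq:equivariance}
g(\gamma p)\,n(\gamma)=g(p)\qquad\text{for all }\gamma\in\pi .
\end{equation}
We define $\sigma$ by restricting $g$ to $\partial_\infty$.

\emph{Step 2: A convex function.}
Let $V$ be the irreducible representation of highest weight $\lambda$. For $c\in G$ and $h\in\ft_\RR$, put
\[
\psi(c,h)=\max\{(\mu-\mu')(h)\mid c\text{ has a nonzero component }V_\mu\to V_{\mu'}\}.
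\]
Let $P_h\supset T$ be the parabolic subgroup whose roots are those with $\alpha(h)\ge0$. The function $\psi$ is subadditive in $c$ and nonpositive on $P_h$. It is therefore invariant under multiplication of $c$ by $P_h$ on either side. If $h$ is regular and $c\in P_hvP_h$ with $v\in W$, it follows that
\[
\psi(c,h)=\max_{\mu\in W\lambda}(\mu-v\mu)(h).
\]
The orbit $W\lambda$ spans $\ft^*$ and has sum zero. So this number is nonnegative, and it vanishes only if $c\in P_h$. Moreover $\psi(c,\cdot)$ is convex and piecewise linear, so it is the maximum of its linear pieces. By the last formula, these pieces belong to $W\lambda-W\lambda$.

\emph{Step 3: The maximum principle.}
Suppose that two collections of data have the same image under $\sigma$. Normalise the corresponding functions $g,g'$ to agree on $\partial_\infty$, and put $b=g^{-1}g'$. For $0<\phi<\pi/2$ put
\[
H=\Re(e^{i\phi}Q),\qquad \Psi(p)=\psi(b(p),H(p)).
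\]
Near any point $p$, each of $g$ and $g'$ takes its values in a single coset of $U(Q(p))$. The roots of this group are strictly positive on $H$ near $p$. Hence $\Psi=\psi(c,H)$ near $p$, for a \emph{constant} $c\in G$. So $\Psi$ extends continuously across $\Gamma$, and it is locally the maximum of finitely many harmonic functions $\nu(H)$ with $\nu\in W\lambda-W\lambda$. By \eqref{eq:equivariance} it descends to a subharmonic function on $\Sigma$. It is nonnegative and vanishes on $\partial D$.

We claim that $\Psi=0$. Otherwise $\Psi$ attains a positive maximum at a point $p$ of some $\partial_j$. Then some $\nu(H)$ with $\nu\neq0$ has a local maximum on $\wS$ at $p$. Write $u-u_j=\rho e^{i\theta}$ and $Z=e^{i\phi}(u-u_j)\nu(f)$, so that
\[
\rho\,\partial_\rho\nu(H)=\Re Z,\qquad\partial_\theta\nu(H)=-\Im Z.
\]
At $p$, the number $Z$ is real and $0\ge\partial_\theta^2\nu(H)=-Z\,\partial_\theta\arg Z$. By (S4) we get $Z>0$. So $\nu(H)$ increases as one moves radially into $\Sigma$, a contradiction.

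\emph{Step 4: Injectivity.}
By Steps 2 and 3, $b$ lies in the Borel subgroup $P_H$ wherever $H$ is regular, which is on a dense set. It therefore has a component in $T$ there. Near any point this component equals that of the constant $c$ above, which is the same in all the Borel subgroups containing $c$ and $T$. So the component is constant. It equals $1$, because $b=1$ on $\partial_\infty$.

On each $\partial_j$, take the point given by (S3), together with one test point in each sector of $Q_j$ at which $B(Q)$ is defined. Choose the test points periodically. If $\phi$ is close enough to $\pi/2$, then $P_H=B(Q)$ at all these points.

Along $\partial_j$ we can write $b=g_j^{-1}c\,g_j'$, where $g_j,g_j'$ are the given $L_j$-valued functions and $c\in G$ is constant. Let $P$ be the parabolic subgroup in (S3). Then $b\in P$ at one point, so $c\in P$, and $b\in P$ along the whole line. Let $\bar b=g_j^{-1}\bar c\,g_j'$ be the projection of $b$ to $L_j$. It is a limit of $T$-conjugates of $b$. At the test points it therefore lies in $L_j\cap B(Q)$ and has trivial component in $T$. By Proposition \ref{prop:steep}(2), $\bar b=1$. Thus $g_j=\bar c\,g_j'$, and $\sigma$ is injective.

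\emph{Step 5: The image.}
By (S1) and Proposition \ref{prop:steep}(1), the source and the target of $\sigma$ are smooth and irreducible of dimension $N$. By Zariski's main theorem, $\sigma$ is an open immersion. Its image is an affine open subset of $\CC^N$, hence the complement of a hypersurface. The number of irreducible components of this hypersurface is the rank of the group of units of the image modulo constants. Computed on the source, this rank is $\sum_jr_j$. The hypersurface contains the $r$ components of $\CC^N\smallsetminus\cR(Q_\infty)$. If $\sum_jr_j=r$, it has no others, and $\sigma$ is surjective.

\emph{Step 6: The two-form.}
For $\gamma\in\pi$, let $S_1,\dots,S_m$ be the jumps of $g$ along a path from a point $p$ to $\gamma p$. Put $\varpi(\gamma)=(S_1|\cdots|S_m|n(\gamma))$. The product of the entries is $1$ by \eqref{eq:equivariance}. By \eqref{eq:cocycle}, the form does not change when the path moves across a vertex. For the same reason, we may replace two consecutive entries $n,S$ by $nSn^{-1},n$. It follows that $\varpi(\gamma)$ is independent of the path and of $p$.

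Concatenating the words for $\gamma$ and $\gamma'$ and moving $n(\gamma)$ to the right, we obtain
\[
\varpi(\gamma)+\varpi(\gamma')=\varpi(\gamma\gamma')+(n(\gamma)|n(\gamma')).
\]
Since $\varpi(\gamma_j)=\varpi_j$ and $\varpi(\gamma_0\cdots\gamma_k)=\sigma^*\varpi$, the formula follows by induction.
\end{proof}

\begin{corollary}\label{cor:reduction}
Suppose in addition that $\sum_jr_j=r$, and that some $L_j$ has a simple factor of rank $r'$ whose loop $Q'$ has degree $N'$ with $N'-r'=N-r$. Then there is a compatible isomorphism $\cB(Q')\simeq\cB(Q_\infty)$.
\end{corollary}

\begin{proof}
Index the simple factors of all the $L_j$ by $i$. The numbers $N_i-r_i$ are nonnegative and add up to $N-r$. So they vanish for all the factors other than the distinguished one, and the corresponding varieties $\cR$ are torsors under their adjoint tori. The map from $T_\ad$ to the product of the adjoint tori of the factors is injective, because $T_\ad$ acts faithfully on $\cR(Q_\infty)$. It is an isomorphism for dimension reasons. Fixing a point in each torsor, we obtain a map $\cR(Q')\to\cR(Q_\infty)$ which induces an isomorphism of quotient stacks.

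This map pulls $\varpi$ back to the form of $\cR(Q')$, since only one of the $n_j$ varies. It pulls $n$ back to $c\,n'c'$ with $c,c'$ constant. It remains to compare the leaves.

We have $\ft=\bigoplus_i\ft_i$, where $\ft_i$ is the span of the coroots of the factor $i$. The monodromy $w$ of $Q_\infty$ is a product of elements $w_i$ with $(w_i-1)\ft\subset\ft_i$. Expanding $wv-v$ as a telescoping sum shows that $w$ fixes $v$ only if every $w_i$ does. Taking orthogonal complements gives $(w-1)\ft=\bigoplus_i(w_i-1)\ft_i$. All the $w_i$ except the distinguished one $w'$ are Coxeter elements, so $\ft'/(w'-1)\ft'\simeq\ft/(w-1)\ft$. Hence $[n]$ and $[n']$ determine each other up to finitely many choices, and their fibres have the same connected components.
\end{proof}

\subsection{Existence of the primitive}

In the applications we are given $f$ and have to find $Q$. The numerical condition in Corollary \ref{cor:reduction} makes this possible.

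\begin{lemma}\label{lem:primitive}
Let $f\colon\wS\to\ft$ be holomorphic and equivariant, with regular values. Suppose that $f|_{\partial_\infty}$ is a positive loop for $G$, that $f|_{\partial_j}$ is a positive loop for $L_j$, and that $\arg\alpha(f)$ is bounded on $\partial_j$ for $\alpha\notin\Phi_j$. Let $N$ and $N_j$ be the winding numbers of the corresponding discriminants. Suppose that $N'-r'=N-r$ for some simple factor of some $L_j$.

Then $N=\sum_jN_j$, and the map $\ft\to\bigoplus_j\ft/\fz_j$ is an isomorphism. Given a $\gamma_j$-equivariant primitive $F_j$ of $f$ near each $\partial_j$, there is a unique equivariant primitive $Q$ on $\wS$ such that $Q-F_j\in\fz_j$ for all $j$.
\end{lemma}

\begin{proof}
The equality $N=\sum_jN_j$ is the argument principle for $\delta(f)$. The span $E$ of all the $\Phi_j$ is stable under $w(\pi)$. So $\prod_{\alpha\notin E}\alpha(f)$ is a function on $\Sigma$ without zeros. Its winding number vanishes on each $\partial D_j$, hence also on $\partial D$. By positivity the product is empty. Thus $E=\ft^*$ and $\sum_jr_j\ge r$.

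On the other hand, $N_i\ge r_i$ for each simple factor, by Proposition \ref{prop:steep}. Hence $N-\sum_jr_j\ge N'-r'=N-r$. This proves the first assertion.

Any primitive of $f$ differs from $F_j$ by a constant $v_j$ near $\partial_j$. There is a unique $v\in\ft$ with $v+v_j\in\fz_j$ for all $j$. After adding $v$, the identity $Q\circ\gamma_j=w(\gamma_j)Q$ holds near $\partial_j$, and hence everywhere. The $\gamma_j$ generate $\pi$.
\end{proof}

Below we use repeatedly that, for a Puiseux series with leading term $au^d$, the angular derivative of the argument tends to $d$.

\begin{lemma}\label{lem:small}
Suppose that $f$ extends holomorphically over $D_j$ as a map to $\ft/W$, with regular values away from $u_j$. Suppose that $L_j$ is the centraliser of $f(u_j)$ and that $Q(u_j)\in\fz_j$. Let $\lambda$ be such that $\nu(f)\not\equiv0$ for all nonzero $\nu\in W\lambda-W\lambda$. Multiply $Q$ by any complex number of modulus one outside a certain finite set. If $D_j$ is then made small enough, $Q_j$ is steep and \textup{(S2)--(S4)} hold on $\partial_j$.
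\end{lemma}

\begin{proof}
We may assume $u_j=0$. For $\alpha\in\Phi_j$ we have $\alpha(f)\sim au^d$ with $d>0$, and $\alpha(Q)\sim au^{d+1}/(d+1)$. This gives (S2) for these roots, and the linear homotopy to $uf$ shows that $Q_j$ is steep.

Let $\alpha\notin\Phi_j$. If $\alpha(Q(0))=0$, then $\alpha(Q)\sim\alpha(f(0))u$ has increasing argument. Otherwise $\alpha(Q(0))$ is not real, for all but finitely many phases. This gives (S2).

Put $Z(u)=Q(0)+uf(0)\in\fz_j$. For $\alpha\notin\Phi_j$ we have $\alpha(Q)/\alpha(Z)\to1$. Along a general ray, $\Im\alpha(Q)$ and $\Im\alpha(Z)$ are therefore nonzero and of the same sign. The parabolic subgroup $P_{-\Im Z}$ then satisfies (S3). Finally $\nu(f)\sim au^d$ with $d\ge0$, which gives (S4).
\end{proof}

A general $\lambda$ satisfies the hypothesis of this lemma, because the $W$-translates of a regular value of $f$ are distinct. Multiplication by a phase is a homotopy of positive loops, so it does not affect the stacks.

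\section{Compound Du Val singularities}\label{sec:local}

In this section, we recall the facts that we need about Du Val singularities, and then prove Theorem \ref{thm:B}.

\subsection{Periods}

Let $\Phi$ be irreducible and simply laced. The weighted homogeneous semiuniversal deformation of the Du Val singularity of type $\Phi$ is a family of surfaces $\cS_v\subset\CC^3$ over $\ft/W$. It admits a simultaneous resolution over $\ft$. Let $\omega$ be the residue two-form, which has positive weight. We use the following classical results.

\begin{enumerate}
\item[(D1)] For regular $v\in\ft$, the group $H_2(\cS_v,\mathbb Z)$ is identified with the root lattice. The identification is locally constant and $W$-equivariant, and $\int_\alpha\omega=\alpha(v)$ for a suitable normalisation \cite{Lo}.
\item[(D2)] The singular points of $\cS_v$ correspond to the irreducible components of $\{\alpha\mid\alpha(v)=0\}$. Each is a Du Val singularity whose vanishing cycles are the roots of that component. The reduced discriminant is $\delta=0$ \cite{Sl}.
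\item[(D3)] Let $X$ be a germ of threefold, smooth or with an isolated singularity, of Milnor number $\mu(X)$. If $t\colon X\to\CC$ is the pullback of $\cS$ by an arc $\kappa\colon(\CC,0)\to(\ft/W,0)$, then $\delta(\kappa)$ vanishes to order $\mu(X)+r$ \cite[Chapter II, Proposition 1.2]{Te}.
\end{enumerate}

By versality, any function $t$ on $X$ with a Du Val zero fibre has such a classifying arc.

\begin{lemma}\label{lem:periods}
In the situation of \textup{(D3)}, let $\Omega$ generate the canonical module of $X$, and define $f$ by \eqref{eq:period} with $\ell=t$. As $u\to0$, the ratios $\alpha(f)/\alpha(\kappa)$ tend to a nonzero constant independent of $\alpha$. In particular $\alpha(f)\sim a_\alpha u^{d_\alpha}$, with $d_\alpha>0$ and $\sum_\alpha d_\alpha=\mu(X)+r$.
\end{lemma}

\begin{proof}
Write $\Omega/dt=\varphi\,\omega$, where $\varphi$ is a unit near the origin of $\CC^3\times\CC$. By simultaneous resolution, the integral of $\varphi(\cdot,u)\,\omega$ over the class $\alpha$ in $\cS_v$ is holomorphic in $(v,u)$. It changes sign under the reflection $s_\alpha$, so it is divisible by $\alpha(v)$. By (D1) and homogeneity, the quotient has the value $\varphi(0)$ at the origin.
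\end{proof}

It follows that $\int_0^uf\,du$ restricts on small circles to a steep loop $Q$ of degree $\mu(X)+r$, whose homotopy class does not depend on $\Omega$. We put $\cB(X,t)=\cB(Q)$. By Proposition \ref{prop:steep}, this stack is smooth of dimension $\mu(X)$.

\subsection{Changing the section}

\begin{theorem}\label{thm:local}
Let $X$ be an isolated threefold singularity, and let $t,t'$ define Du Val hyperplane sections. Then there is a compatible isomorphism $\cB(X,t)\simeq\cB(X,t')$.
\end{theorem}

\begin{proof}
Put $t_\eps=t+\eps(t'-t)$. We first compare $t$ with $t_\eps$ for small $\eps$. Let $\Phi$ be the type of $t$. The surfaces $\{t_\eps=u\}$ form a deformation of $\{t=0\}$, so they are induced by a holomorphic map $(u,\eps)\mapsto f_\eps(u)\in\ft/W$. Fix a disc $D$ around $0$, so small that $\delta(f_0)$ vanishes only at $0$ and that the leading terms of the $\alpha(f_0)$ dominate on $\partial D$.

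For small $\eps$, let $u_0=0,u_1,\dots,u_k$ be the zeros of $\delta(f_\eps)$ in $D$. They lie in a disc $|u|<\eta$, where $\eta\to0$ with $\eps$. Join them by segments to a general point $p$ with $|p|=\eta$. Lift $f_\eps$ to $\ft$ along these segments, and let $L_j$ be the centraliser of $f_\eps(u_j)$. Let the $D_j$ be small discs around the $u_j$.

The singular point of $X$ is a singular point of the fibre $\{t_\eps=0\}$. By (D2) it is a Du Val singularity of that fibre, corresponding to a simple factor of $L_0$ of some rank $r'$. By (D1), the projection of $f_\eps$ to this factor is a period map for $(X,t_\eps)$. Lemma \ref{lem:periods}, applied to $t_\eps$ and to $t$, gives
\[
N'-r'=\mu(X)=N-r .
\]
We can therefore apply Lemma \ref{lem:primitive} with $F_j=\int_{u_j}^uf_\eps\,du$. It gives $\sum_j r_j=r$, and an equivariant primitive $Q$ with $Q(u_j)\in\fz_j$.

We have to control $Q$ on $\partial D$. Since the $f_\eps$ are uniformly bounded, $Q(p)$ lies at distance $O(\eta)$ from each $\fz_j$. These subspaces have zero intersection, and only finitely many configurations of them can occur. Hence $Q(p)=O(\eta)$. Integrating radially from $p$, we see that $Q_\infty$ is $C^1$-close to the loop $\int_0^uf_0\,du$, up to the action of $W$. So $Q_\infty$ is steep, satisfies (S2), and defines $\cB(X,t)$.

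The conditions at the holes follow from Lemma \ref{lem:small}. Corollary \ref{cor:reduction} now gives a compatible isomorphism $\cB(X,t_\eps)\simeq\cB(X,t)$.

Let $C\subset\CC$ be the set of $\eps$ for which $\{t_\eps=0\}$ is Du Val. By finite determinacy, the set where it has a given type is constructible. We have just seen that finitely many types cover a neighbourhood of $0$. So $C$ has finite complement and is connected. The comparison above applies near every point of $C$. The compatible isomorphism class of $\cB(X,t_\eps)$ is therefore locally constant on $C$, hence constant.
\end{proof}

\subsection{The weighted homogeneous case}\label{subsec:homogeneous}

If $X$, $t$ and $\Omega$ are weighted homogeneous, then $f=u^{s-1}v$, where $v$ is regular and $s=\operatorname{wt}(\Omega)/\operatorname{wt}(t)$. The loop $u^sv$ is the same on all circles, up to a positive factor. By Remark \ref{rem:wild}, $\cB(X,t)$ is the stack of Stokes data of an isoclinic class of slope $s$.

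The elements of $W$ having a regular eigenvector with a given eigenvalue are conjugate \cite[Theorem 4.2]{Sp}, and the regular vectors in an eigenspace form a connected set. So this stack depends only on $(G,s)$, by Lemma \ref{lem:homotopy}.

If the equation has weight $1$, then $\operatorname{wt}(\Omega)$ is the sum of the weights of the variables minus $1$. For example, $x^2+y^3+\xi^4+z^5$ has $\operatorname{wt}(\Omega)=17/60$. Its section $z=0$ gives $(E_6,17/12)$, and its section $\xi=0$ gives $(E_8,17/15)$. The other rows of the table are computed in the same way, and Corollary \ref{cor:table} follows from Theorem \ref{thm:local}.

\section{Affine threefolds}\label{sec:global}

We now pass from small circles to large ones. The special member of the pencil will now have the smaller group, and its Stokes diagram will lie on the boundary of a large hole.

\subsection{Admissible directions}

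We consider surfaces $x^2+P(y,\zeta)=0$ in three families, where $a,p,q\in\CC[\zeta]$ and $b\in\CC$.
\begin{itemize}
\item[(A)] $P=y^2+q$. The type is $A_n$ if $\deg q=n+1\ge2$.
\item[(D)] $P=ay^2+by+q$. The type is $D_n$ if $\deg a=1$ and $\deg q=n-1\ge3$.
\item[(E)] $P=y^3+py+q$, with $\deg p\le3$ and $\deg q\le5$. The type is the first of the following that applies: $E_8$ if $\deg q=5$; $E_7$ if $\deg p=3$; $E_6$ if $\deg q=4$; $D_4$ if $\deg(4p^3+27q^2)=6$.
\end{itemize}
If $P$ has type $\Phi$, then $x^2+P$ is the sum of a weighted homogeneous Du Val equation, its \emph{principal part}, and of terms of lower weight. A change of coordinates with constant Jacobian identifies the surface with some $\cS_v$. For a fixed principal part, the point $v\in\ft/W$ is a polynomial function of the other coefficients.

Let $Y=\{x^2+P(y,z,\xi)=0\}$ be as in the introduction, and let $\Omega$ be its residue three-form. Given a linear form $\ell$ in $(z,\xi)$, we choose a complementary linear coordinate $\zeta$. We consider $\ell$ up to a scalar, which by Lemma \ref{lem:homotopy} will not affect the stacks.

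\begin{definition}\label{def:admissible}
The direction $\ell$ is \emph{admissible} if the following conditions hold.
\begin{enumerate}
\item The surfaces $\{\ell=u\}$ have a type $\Phi$ and a principal part which are independent of $u$.
\item The polynomial map $f\colon\CC\to\ft/W$ given by \eqref{eq:period} satisfies $\alpha(f)\to\infty$ as $u\to\infty$, for all $\alpha\in\Phi$.
\item The Puiseux expansion of $f$ at infinity has no term in $u^{-1}$.
\end{enumerate}
We let $G_\ell$ be the adjoint group of type $\Phi$, and $\Theta_\ell$ the part of $\int f\,du$ with positive exponents.
\end{definition}

Condition (3) is automatic if the monodromy $w$ at infinity fixes no nonzero vector. It is a condition on $Y$ only, and it does not restrict the formal monodromy $n$ of the Stokes data.

\begin{lemma}\label{lem:euler}
If $\ell$ is admissible and $N=\deg\delta(f)$, then $N-r$ depends only on $Y$.
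\end{lemma}

\begin{proof}
Only finitely many fibres are singular, so $Y$ has isolated singularities. Let $m$ run over the singular points of the fibres, and let $r_m$ be their ranks. A smooth fibre has Euler characteristic $1+r$, so $\chi(Y)=1+r-\sum_mr_m$. By (D2) and Lemma \ref{lem:periods}, $N=\sum_m(\mu(Y,m)+r_m)$. Hence $N-r=1-\chi(Y)+\sum_{m\in Y}\mu(Y,m)$.
\end{proof}

\subsection{Degeneration of the periods}

Suppose that polynomials $P_k$ of type $\Phi$, defining smooth surfaces, converge within one of the three families to a polynomial of type $\Phi_0$. A large weighted sphere is transverse to all the surfaces near the limit. For large $k$, the part of the $k$-th surface inside this sphere is therefore a Milnor fibre of type $\Phi_0$. This gives an embedding $\Phi_0\subset\Phi$. The periods of $\Phi_0$ converge to those of the limit, up to its Weyl group.

\begin{lemma}\label{lem:escape}
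The periods of the roots of $\Phi\smallsetminus\Phi_0$ which are not orthogonal to $\Phi_0$ tend to infinity.
\end{lemma}

\begin{proof}
We use descending induction on the rank of $\Phi_0$, and we may pass to subsequences. There is nothing to prove if $\Phi_0=\Phi$.

Otherwise, use the weights of $\Phi_0$. The coefficients of $P_k$ of higher weight than the principal part of the limit are not all zero, and they tend to zero. Rescale the variables so that the largest of these coefficients has modulus $1$. The scaling factor tends to infinity. So the coefficients of lower weight now tend to zero, and all periods have been divided by a number which tends to infinity.

A subsequence of the rescaled polynomials converges. By the definition of the families, the limit has a type $\Phi_1$ with $\Phi_0\subsetneq\Phi_1\subset\Phi$. Its surface has a singularity at the origin with vanishing cycles $\Phi_0$.

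Let $\alpha\notin\Phi_0$ be a root which is not orthogonal to $\Phi_0$. If $\alpha\in\Phi_1$, its rescaled period stays away from zero by (D2). If $\alpha\notin\Phi_1$, its rescaled period tends to infinity by induction. In both cases the original period tends to infinity.
\end{proof}

From now on, suppose that $z$ is admissible, and put $\ell_\eps=z+\eps\xi$. We use $\zeta=\xi$ as the complementary coordinate. The fibres of $\ell_\eps$ are given by $P(y,u-\eps\xi,\xi)$, and these polynomials converge as $\eps\to0$, uniformly for bounded $u$.

\begin{lemma}\label{lem:bounded}
For each $R$, the singular points of the fibres $\{\ell_\eps=u\}$ with $|u|\le R$ stay bounded as $\eps\to0$.
\end{lemma}

\begin{proof}
These points satisfy $x=P=P_y=0$ and $P_\xi=\eps P_z$. If the assertion fails, the curve selection lemma gives a meromorphic arc of such points going to infinity, along which $\eps\to0$ and $u$ is bounded.

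The coordinate $y$ is bounded whenever $(z,\xi)$ is. This follows from $P=0$ in the families (A) and (E), and from $P_\xi=\eps P_z$ in the family (D). So $(z,\xi)\to\infty$. The discriminant of $P$ with respect to $y$ vanishes on the arc, and by Definition \ref{def:admissible}(1) its leading coefficient in $\xi$ is constant. Hence $z\to\infty$.

The singularities of $Y$ are isolated, so $P_z$ does not vanish identically on the arc. Differentiating $P=0$ then gives $dz=-\eps\,d\xi$. Thus $z$ and $\xi$ have poles of orders $0<i<j$, and
\[
u=z-\xi\,\frac{dz}{d\xi}\sim\Big(1-\frac ij\Big)z
\]
is unbounded, a contradiction.
\end{proof}

Let $\eps$ tend to $0$ along a sequence of admissible directions, and let $f_\eps$ be the period map of $\ell_\eps$. Passing to a subsequence, we may fix the type $\Phi$ of $\ell_\eps$ and the embedding of the type $\Phi_0$ of $z$. A root in the span of $\Phi_0$ has bounded period, so it lies in $\Phi_0$ by Lemma \ref{lem:escape}. Hence $\Phi_0$ is the root system of a Levi subgroup $L_0$.

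By Lemma \ref{lem:bounded} and (D2), on any fixed disc and for small $\eps$, only roots in $\Phi_0$ can vanish on $f_\eps$. The monodromy over the disc thus lies in $W_0$, and we can write
\[
f_\eps=c_\eps+g_\eps .
\]
Here $c_\eps$ is a single-valued holomorphic function with values in $\fz_0$. The function $g_\eps$ has values in the span of the coroots of $\Phi_0$, and $g_\eps\to f_0$ locally uniformly modulo $W_0$. For $\alpha\notin\Phi_0$ we put $A_\alpha=\alpha(c_\eps(0))$.

\begin{lemma}\label{lem:constant}
For $\alpha\notin\Phi_0$, we have $\alpha(c_\eps)/A_\alpha\to1$ and $\alpha(f_\eps)/A_\alpha\to1$, locally uniformly. If $\alpha$ is not orthogonal to $\Phi_0$, then $A_\alpha\to\infty$.
\end{lemma}

\begin{proof}
If $\alpha$ is orthogonal to $\Phi_0$, then $\alpha(f_\eps)=\alpha(c_\eps)$. Otherwise the difference is locally bounded, and $\alpha(f_\eps)\to\infty$ locally uniformly by Lemma \ref{lem:escape}. In both cases the ratio of the two functions tends to $1$, and $\alpha(c_\eps)$ eventually has no zero on any given disc.

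The polynomial maps $f_\eps$ have bounded degree. So the functions $\alpha(c_\eps)/A_\alpha$ are algebraic of bounded degree: Each is constant or takes every value at most $M$ times, with $M$ independent of $\eps$. Holomorphic functions which omit $0$ and take the value $2$ at most $M$ times form a normal family, by Montel's theorem. By Hurwitz's theorem, any limit is an entire function without zeros, which is constant or takes every value at most $M$ times. Such a function is a polynomial, hence constant, and its value at $0$ is $1$.
\end{proof}

\subsection{Changing the direction}

\begin{theorem}\label{thm:global}
Suppose that all but finitely many directions are admissible. Then for any admissible $\ell$ and $\ell'$ there is a compatible isomorphism $\cB(G_\ell,\Theta_\ell)\simeq\cB(G_{\ell'},\Theta_{\ell'})$.
\end{theorem}

\begin{proof}
The admissible directions form a connected subset of $\mathbb P^1$, so it suffices to show that the compatible isomorphism class is locally constant. In the situation above, we must therefore find one term of the given sequence for which $\ell_\eps$ and $z$ give compatibly isomorphic stacks. We are free to pass to subsequences.

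\emph{Step 1: The primitive.}
Choose $R_0$ so large that the leading terms of the $\alpha(f_0)$ dominate for $|u|\ge R_0$. On compact annuli in this region, $g_\eps$ is a Laurent series in a fixed root of $u$. Its coefficient of $u^{-1}$ is invariant under the monodromy. Pair this coefficient with an invariant class in the root lattice of $\Phi_0$. Up to the factor $2\pi i$, the result is the integral of $\Omega$ over the three-cycle swept out by the class above a circle. As $\eps$ varies, this cycle moves by an isotopy in the smooth part of $Y$. So the integral is constant, and it vanishes by Definition \ref{def:admissible}(3) for $z$.

Termwise integration therefore gives equivariant primitives $F_\eps$ of $g_\eps$. They converge on compact annuli to a primitive of $f_0$, which differs from $\Theta_z$ by bounded terms.

Let $D_0$ be the disc of radius $R_0$. Let $D_1,\dots,D_k$ be small discs around the zeros $u_j$ of $\delta(f_\eps)$ outside $D_0$, and for $j\geq1$ let $L_j$ be the centraliser of $f_\eps(u_j)$. Let $D$ be a sufficiently large disc, depending on $\eps$. By Lemmas \ref{lem:euler} and \ref{lem:constant}, the hypotheses of Lemma \ref{lem:primitive} hold, with $\Phi_0$ as the distinguished factor. We obtain $\sum_jr_j=r$ and an equivariant primitive $Q$ of $f_\eps$. It satisfies $Q(u_j)\in\fz_j$ for $j\ge1$, and near $\partial_0$ we have
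\[
Q=Z_\eps+F_\eps,\qquad Z_\eps(u)=C_\eps+\int_0^uc_\eps\,du,\qquad C_\eps\in\fz_0 .
\]
For any fixed $R>R_0$, this formula holds up to radius $R$ once $\eps$ is small. We now enlarge $D_0$ to a suitable radius $R$, which will be chosen before $\eps$.

\emph{Step 2: Conditions \textup{(S1)--(S3)} on $\partial_0$.}
The roots in $\Phi_0$ only see $F_\eps$. For large $R$ and small $\eps$, they satisfy (S2), and the loop $Q_0$ is steep for $L_0$ and defines $\cB(G_z,\Theta_z)$.

For $\alpha\notin\Phi_0$, we may assume that $\alpha(C_\eps)/A_\alpha$ has a limit $m_\alpha\in\mathbb P^1$. We may also assume that the arguments of $A_\alpha$ and, when $m_\alpha=\infty$, of $\alpha(C_\eps)$ converge. By Lemma \ref{lem:constant} we have $\alpha(F_\eps)/A_\alpha\to0$, and there are two cases.
\begin{itemize}
\item If $m_\alpha$ is finite, then $\alpha(Q)/A_\alpha\to m_\alpha+u$. Its argument has positive derivative when $R>|m_\alpha|$.
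\item If $m_\alpha=\infty$, then $\alpha(Q)/\alpha(C_\eps)\to1$. After multiplying $Q$ by a general phase, $\alpha(Q)$ is nowhere real on $\partial_0$ for small $\eps$.
\end{itemize}
This proves (S2). In both cases $\alpha(Q)/\alpha(Z_\eps)\to1$ on $\partial_0$, and at a general point of $\partial_0$ the limiting arguments are not multiples of $\pi$. At such a point $\Im\alpha(Q)$ and $\Im\alpha(Z_\eps)$ have the same sign for small $\eps$. Since $Z_\eps\in\fz_0$, this proves (S3).

\emph{Step 3: Condition \textup{(S4)} on $\partial_0$.}
Put $A_\alpha=1$ for $\alpha\in\Phi_0$. For every root $\alpha$, the function $\alpha(f_\eps)/A_\alpha$ then converges on compact annuli to a Puiseux series of degree $\ge0$ at infinity. We may assume that all the ratios $A_\alpha/A_\beta$ converge in $\mathbb P^1$.

For $v\ne v'$ in $W$, let $E=(v-v')\ft^*$. This is the annihilator of the fixed space of $vv'^{-1}$. That fixed space is an intersection of root hyperplanes, so $E$ is spanned by roots. Choose a root $\beta\in E$ such that $A_\alpha/A_\beta$ is bounded for all roots $\alpha\in E$. For $\nu\in E$, the function $\nu(f_\eps)/A_\beta$ converges to a Puiseux series $\varphi_\nu$, which depends linearly on $\nu$. Since $\deg\varphi_\beta\ge0$, we have $\deg\varphi_\nu\ge0$ outside a proper subspace of $E$.

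Choose a regular dominant character $\lambda$ such that $(v-v')\lambda$ avoids this subspace for every pair $v\neq v'$. For large $R$, the finitely many functions $u\varphi_\nu$ with $0\ne\nu\in W\lambda-W\lambda$ have no zero on $|u|=R$, and their arguments have positive derivative. Hence (S4) holds on $\partial_0$ for small $\eps$.

\emph{Step 4: Conclusion.}
Fix $R$ and then $\eps$ as required by Steps 2 and 3. None of the $\nu(f_\eps)$ vanishes identically, so Lemma \ref{lem:small} applies to $D_1,\dots,D_k$. It may require a small change of phase, which preserves the open conditions obtained on $\partial_0$. Near infinity, $Q$ differs from $\Theta_{\ell_\eps}$ by bounded terms, up to the phase. For large $D$, the loop $Q_\infty$ is therefore steep, satisfies (S2), and defines $\cB(G_{\ell_\eps},\Theta_{\ell_\eps})$. Corollary \ref{cor:reduction} completes the proof.
\end{proof}

Together with Remark \ref{rem:wild}, this proves Theorem \ref{thm:A}.

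\section{An example: Two levels for $E_7$, one level for $E_8$}\label{sec:example}

We finish with a threefold which is not weighted homogeneous:
\[
Y\colon\quad x^2+y^3+y\xi^3+z\xi^4+z^5=0 .
\]

\subsection{The general direction}

Let $\ell=\xi-cz$ with $c^4\ne-1$. Its fibres have type $E_8$. Rescale $(x,y,z)$ by $(u^{5/2},u^{5/3},u)$. As $u\to\infty$, the fibre tends to the surface
\[
x^2+y^3+z(1+cz)^4+z^5=0,
\]
which is smooth because the binary form $z(\xi^4+z^4)$ has distinct factors. The two-form is multiplied by $u^{1/6}$. So $\Theta_\ell$ is isoclinic of slope $7/6$, and $N=240/6=40$.

The monodromy is a regular element of order $6$. The dimension of its fixed space is the number of exponents divisible by $6$ \cite[Theorem 4.2]{Sp}, which is zero for $E_8$. Hence $\ell$ is admissible.

\subsection{The special direction}

The fibres of $z$ are $x^2+y^3+y\xi^3+u\xi^4+u^5=0$, of type $E_7$. Rescaling $(x,y,\xi)$ by $(u^{9/2},u^3,u^2)$ multiplies the two-form by $u^{1/2}$. The limit is $x^2+y^3+y\xi^3+\xi^4=0$, whose only singular point has type $E_6$. So the $54$ roots outside a subsystem $E_6$ have periods of order $u^{1/2}$.

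Rescaling instead by $(u^{5/2},u^{5/3},u)$ gives the smooth limit $x^2+y^3+\xi^4+1=0$. So the $72$ roots of $E_6$ have periods of order $u^{1/6}$, and $N=27+12=39$. We obtain
\[
\Theta_z=v_1z^{3/2}+v_2z^{7/6}+\cdots,
\]
where the centraliser of $v_1$ has type $E_6$ and $v_2$ is regular for this subsystem. The monodromy acts by $-1$ on $v_1$, and by a regular element of order $6$ on the Cartan subalgebra of $E_6$. No exponent of $E_6$ is divisible by $6$, so there is no fixed vector, and $z$ is admissible.

\subsection{The isomorphism}

Theorem \ref{thm:A} gives an isomorphism
\[
\cB\big(E_7,\ v_1z^{3/2}+v_2z^{7/6}+\cdots\big)\simeq\cB(E_8,\,7/6)
\]
of stacks of dimension $39-7=40-8=32$, and a Poisson isomorphism of the wild character varieties. Thus the transform can change the number of levels as well as the group.

\end{document}
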